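# Adding relations of a fixed power to large groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A group is *large* if it has a finite index subgroup that maps onto a non-abelian free group. Lackenby [11] showed that largeness survives finitely many relations $g_1^n=\dots=g_r^n=1$, provided that $n$ is suitably divisible and big enough. In his theorem, how big $n$ must be depends on the group and on the elements. We show that a single threshold works for all groups, all elements and any number of relations.

**Theorem 1.1.** *There is an absolute constant $N$ with the following property. Let $G$ be a large group, and let $H$ be a finite index normal subgroup that maps onto a non-abelian free group. Let $g_1,\dots,g_r\in G$, and let $m$ be a positive integer such that each $g_i^m$ lies in $H$, for example $m=[G:H]$. Then $G/\langle\!\langle g_1^{mn},\dots,g_r^{mn}\rangle\!\rangle$ is large for every $n\ge N$.*

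The factor $m$ cannot be dropped, as the example $\mathbb Z_m*\mathbb Z_m$ in [11] shows. For free groups it is not needed.

**Theorem 1.2.** *There is an absolute constant $N$ such that $F/\langle\!\langle g_1^n,\dots,g_r^n\rangle\!\rangle$ is large for every non-abelian free group $F$, all $g_1,\dots,g_r\in F$ and every $n\ge N$.*

Olshanskii and Osin [13] gave a short proof of Lackenby's theorem that does not require finite generation. Their threshold still depends on the elements. Button and Thillaisundaram [2] proved that finitely presented groups of $p$-deficiency greater than one are large. For $F$ of rank $d$, this gives the conclusion of Theorem 1.2 when $n$ has a prime power divisor greater than $r/(d-1)$. The resulting threshold depends only on $r$, but it tends to infinity with $r$. For prime $n$, it allows fewer than $(d-1)n$ relations.

Removing the dependence on $r$ leads to the Burnside problem. If the free Burnside group $B(2,n)$ is finite, then it is one of the quotients in Theorem 1.2. So any valid $N$ is an exponent beyond which all the groups $B(2,n)$ are infinite. We do not determine the least $N$, and our constant is not explicit. We obtain Theorem 1.2 by combining Agol's theorem [1] with the following result.

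**Theorem 1.3.** *Let $n$ be a sufficiently large integer that is odd or divisible by $128$. Then $B(2,n)$ is the direct limit of a sequence of surjections $F_2=G_0\to G_1\to\cdots$, where each $G_j$ is a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex.*

The groups $G_j$ are those constructed by Coulon [3, 4, 5], following Delzant and Gromov [8]. Our contribution is to cubulate them. As in Wise's cubulation of small cancellation groups [17], the walls of $G_{j+1}$ are made by joining walls of $G_j$ across the new relators. When the exponent is fixed, there is an obstacle: a wall made in this way may run alongside a later relator for arbitrarily many periods. To prevent this, we allow two different lengths for the joins. We choose between them using a colouring of the relators that disagrees with each of a prescribed finite list of periodic patterns. The disagreement occurs within a number of periods that is independent of the list.

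**Corollary 1.4.** *If $d\ge2$ and $n\ge N$, then every finitely presented group that maps onto $B(d,n)$ is large.*

Every Kazhdan group is a quotient of a finitely presented Kazhdan group [16], so these Burnside groups do not have property (T). Osajda [14] proved the latter statement when $n$ has a proper divisor $n'$ with $B(d,n')$ infinite.

In Section 3, we use Theorem 1.1 to make Lackenby's theorem on Dehn surgery independent of the link.

## 2. Proofs of the main theorems

We first reduce everything to Theorem 1.3. The passage from Theorem 1.2 to Theorem 1.1 is as in [11] and [13]. Let $\psi\colon H\to F$ be a surjection onto a non-abelian free group, and let $t$ run over coset representatives for $H$. The normal closure of the $g_i^{mn}$ in $G$ is the normal closure in $H$ of the elements $(tg_i^mt^{-1})^n$. So the image of $H$ in the quotient maps onto $F/\langle\!\langle\psi(tg_i^mt^{-1})^n\rangle\!\rangle$, which is large.

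For Corollary 1.4, note that $B(d,n)$ is a direct limit of groups covered by Theorem 1.2. A surjection from a finitely presented group onto the limit lifts to a surjection onto one of the terms.

For Theorem 1.2, we may assume that $F=F_2$. Every $n$ has a divisor $n'\ge n/64$ that is odd or divisible by $128$. Apply Theorem 1.3 to $n'$. The elements $g_i^n$ are trivial in some $G_j$, so $F/\langle\!\langle g_1^n,\dots,g_r^n\rangle\!\rangle$ maps onto $G_j$. Now use Agol's theorem (Corollary 1.2 of [1]): *a non-elementary hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex is linear and large, and its quasi-convex subgroups are separable.*

The rest of this section proves Theorem 1.3.

### The approximating groups

We call an isometric action *geometric* if it is metrically proper and cobounded. Suppose that $G$ acts geometrically on a $\delta_X$-hyperbolic length space $X$. By a *geodesic* $[x,y]$ we mean a path of length at most $d(x,y)+\delta_X$. We write $\|g\|$ for the stable translation length of $g$.

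If $g$ has infinite order, its *axis* $\ell_g$ is the set that Coulon calls its cylinder. This is a path-connected set that depends only on the pair of fixed points of $g$ at infinity. It lies at Hausdorff distance $O(\delta_X)$ from a bi-infinite $(1,O(\delta_X))$-quasi-geodesic, so we treat it as a line. For an axis $\ell$, put
$$\pi_\ell(x)=\{y\in\ell: d(x,y)\le d(x,\ell)+\delta_X\},\qquad d_\ell(A)=\operatorname{diam}\pi_\ell(A),\qquad d_\ell(A,B)=d_\ell(A\cup B).$$

Given a family $\mathcal Y$ of axes, the *cone-off* $(\dot X,\dot d)$ is obtained by attaching a hyperbolic cone of radius $\rho$ along each $Y\in\mathcal Y$. Two points at distance $t$ in the path metric of $Y$ are at distance $\mu(t)$ in the cone. Here $\mu$ is concave, $\mu(t)\le t$, and $\mu(t)=2\rho$ for $t\ge\pi\sinh\rho$. Distinct apices are at least $2\rho$ apart.

**Theorem 2.1 (Coulon).** *There are constants $\delta\ge1$, $\rho\ge10^6\delta$ and $D\in\mathbb N$ with the following property. For arbitrarily small $\varepsilon\in(0,1/\delta)$ there is $\tau>0$ such that the following holds for every sufficiently large $n$ that is odd or divisible by $128$.*

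*There is a sequence of surjections $F_2=G_0\to G_1\to\cdots$ with direct limit $B(2,n)$. Each $G_j$ is non-elementary and acts geometrically on a $\delta$-hyperbolic length space $X_j$, and $X_0$ is a Cayley tree. For each $j$, write $G=G_j$, $\bar G=G_{j+1}$ and $\bar X=X_{j+1}$, and let $X$ be $X_j$ with its metric multiplied by $\varepsilon$. Then:*

*(i) If $\ell_g\ne\ell_h$ are axes in $X$, then $d_{\ell_g}(\ell_h)\le D(\max\{\|g\|,\|h\|\}+1)$.*

*(ii) There is a $G$-invariant family $\mathcal Y$ of axes in $X$, and each $Y\in\mathcal Y$ is the axis of an element $a_Y$ with $\tau\le\|a_Y\|\le1$. The kernel $K$ of $G\to\bar G$ is generated by the groups $K_Y=K\cap\operatorname{Stab}(Y)=\langle a_Y^n\rangle$.*

*(iii) The cone-off $\dot X$ is $\delta$-hyperbolic, and $\bar X=\dot X/K$ with the quotient metric $\bar d$. If $z\in\dot X$ is at distance $s$ from the set of apices, then each non-trivial element of $K$ moves $z$ by at least $\min\{s,\rho/5\}$.*

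This records the construction in Proposition 6.1 of [4] for odd $n$ (see also [3]), and in the induction step in Section 5 of [5] for even $n$. There, $\varepsilon$ and $\tau$ are determined by an auxiliary integer $n_1$, which may be taken as large as we wish, and $\varepsilon\to0$ as $n_1\to\infty$. The exponent is then any $n\ge n_1$ of the stated type. Part (i) is the analogue of Margulis' lemma in those papers, together with their uniform bounds on the invariants $A$ and $\nu$. Parts (ii) and (iii) come from their small cancellation theorem.

From now on, $O(1)$ denotes a quantity bounded in terms of $\delta$, $\rho$ and $D$ alone, and *near* means within distance $O(1)$. We use the following consequences of tree approximation freely.

- Projection to an axis increases distances by at most $O(1)$.
- A geodesic from $x$ to a point of $\ell$ passes near $\pi_\ell(x)$.
- Unless $d_\ell(x,y)=O(1)$, the geodesic $[x,y]$ goes directly to $\pi_\ell(x)$, runs alongside $\ell$ to $\pi_\ell(y)$, and then goes directly to $y$, up to an error $O(1)$.
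- For distinct axes, $d_\ell(\ell')$ and $d_{\ell'}(\ell)$ both equal the length for which the axes run alongside each other, up to an error $O(1)$.

### Walls

A *wall* in $X$ is a pair $(f,C)$, where $C\subset X$ is a non-empty closed set and $f\colon X\to\mathbb Z/2$ is locally constant on $X-C$. We call $C$ the *carrier*. The wall *cuts* an axis $\ell$ if $d_\ell(C)<\infty$ and $f$ takes different values on the two ends of $\ell$. In that case $C$ meets $\ell$.

A *wall system* is a $G$-invariant set of walls, with finitely many orbits, such that the stabiliser of each wall acts coboundedly on its carrier. Only finitely many walls of a system have carriers that meet a given bounded set.

Put $\lambda=D+4$ and $c=3\lambda+10$. Let $S$ be a finite set of elements of infinite order. A wall system is *$(\alpha,S)$-good* if:

- (W1) every axis is cut by some wall;
- (W2) every carrier is $\alpha$-quasi-convex;
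- (W3) $d_{\ell_g}(C)\le c\|g\|+\alpha$ for every carrier $C$ and every $g\in S$.

By invariance, (W3) then also holds for conjugates of elements of $S$.

**Proposition 2.2.** *There is a constant $\alpha$, depending only on $\delta$, $\rho$ and $D$, with the following property. If $\varepsilon\le1/\alpha$ and $n$ is sufficiently large, then $X_j$ has an $(\alpha,S)$-good wall system for every $j$ and every finite set $S\subset G_j$ of elements of infinite order.*

A good wall system cubulates $G_j$, as follows. Discard the walls that cut no axis, and fix $o\in X_j$. Each remaining wall partitions $G_j$ according to the value of $f(go)$. The stabiliser of the wall is quasi-convex, and it has finitely many orbits on the edges of the Cayley graph that cross the partition. By Sageev's theorem ([15], see also [9]), a hyperbolic group acts cocompactly on the CAT(0) cube complex dual to finitely many orbits of such partitions.

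If a wall cuts $\ell_g$, then the number of its translates separating $1$ from $g^i$ tends to infinity with $i$. So $g$ fixes no vertex. Vertex stabilisers are therefore torsion subgroups of a hyperbolic group, and hence finite. Thus the action is proper, and Proposition 2.2 implies Theorem 1.3.

We prove the proposition by induction on $j$. In the tree $X_0$, take the walls defined by the midpoints of the edges. Now assume the proposition for $j$, and adopt the notation of Theorem 2.1. By Agol's theorem, $G$ is virtually torsion-free and its quasi-convex subgroups are separable. The family $\mathcal Y$ has finitely many orbits, since $\|a_Y\|\le1$.

Fix a finite set $S\subset G$ of elements of infinite order whose axes are not in $\mathcal Y$. It will be specified later. Apply the inductive hypothesis to $S$ together with one $a_Y$ for each orbit in $\mathcal Y$. Since $\varepsilon\alpha\le1$, this gives a $(1,S)$-good wall system $\mathcal W$ in $X$. Moreover,
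$$d_Y(C)\le c+1,\qquad d_Y(Y')\le2D \tag{1}$$
for all its carriers $C$ and all distinct $Y,Y'\in\mathcal Y$.

Let $L$ be a large constant, depending only on $\delta$, $\rho$ and $D$. In Claims 1 to 5, the terms $O(1)$ are independent of $L$, and we choose $L$ to dominate them.

### An aperiodic colouring

A *chain* from $x$ to $y$ is a sequence $x=Z_0,Z_1,\dots,Z_m,Z_{m+1}=y$, where $Z_1,\dots,Z_m\in\mathcal Y$, consecutive axes are distinct, and $d_{Z_i}(Z_{i-1},Z_{i+1})\ge L/4$ for $1\le i\le m$. Given a chain, pick $u_i\in\pi_{Z_i}(Z_{i-1})$ and $u_i'\in\pi_{Z_i}(Z_{i+1})$.

*Claim 1.* The projections of $x$ and $y$ to $Z_i$ are near $u_i$ and $u_i'$ respectively. The geodesic $[x,y]$ passes near $u_1,u_1',\dots,u_m,u_m'$, in this order.

Suppose that $\pi_{Z_i}(x)$ is within $L/8$ of $u_i$, as it is for $i=1$. Then a geodesic from $x$ to $\pi_{Z_{i+1}}(x)$ has a long projection to $Z_i$, and so passes near $Z_i$. All points of this geodesic have nearly the same projection to $Z_{i+1}$. Hence $\pi_{Z_{i+1}}(x)$ is near $u_{i+1}$, by (1). This error does not depend on the error at the previous step, so the statement about $x$ follows by induction. The statement about $y$ is symmetric. Thus $[x,y]$ passes near $u_i$ and then near $u_i'$. The same is true of $[x,u_{i+1}]$, which gives the order. This proves the claim.

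Let $\ell=\ell_g$ be an axis not in $\mathcal Y$. By (1), the projections to $\ell$ of distinct members of $\mathcal Y$ overlap in length $O(1)$. Applying this to $Y$ and $gY$ gives
$$d_\ell(Y)\le\|g\|+O(1)\quad\text{for all }Y\in\mathcal Y. \tag{2}$$
Call $Y$ *major* for $\ell$ if $d_\ell(Y)\ge L/2$. Call $\ell$ *admissible* if some $Y$ is major for it, and $d_\ell(Y)\le L/100$ whenever $Y$ is not major. Let $\mathcal L$ be the set of admissible axes of conjugates of elements of $S$. It has finitely many $G$-orbits.

The major axes of $\ell\in\mathcal L$, ordered along $\ell$, form a sequence $(Y_i)_{i\in\mathbb Z}$. The stabiliser of $\ell$ acts on the indices by translations, and possibly reflections. Let $p(\ell)$ be the least positive translation that occurs. A *string* of $\ell$ of length $s$ is a sequence $Y_i,\dots,Y_{i+s}$ or its reverse.

*Claim 2.* Distinct $\ell,\ell'\in\mathcal L$ have no common string of length $(\lambda-1)\max\{p(\ell),p(\ell')\}$.

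Suppose that $Z_0,\dots,Z_s$ is such a string. For $i<s$, a point $z_i\in\pi_{Z_i}(Z_{i+1})$ is near both axes. Let $g\in\operatorname{Stab}(\ell)$ shift the indices forwards by $p=p(\ell)$. Since $(D+2)p<s$, the point $g^{D+2}z_0$ is near $z_{(D+2)p}$. So $d_\ell(\ell')\ge(D+2)\|g\|-O(1)$. The same holds for the corresponding element $g'$ of $\operatorname{Stab}(\ell')$. This contradicts (i), because $\|g\|\ge L/2-O(1)$ by (2). This proves the claim.

Orient $\ell\in\mathcal L$, so that the indices increase along it. Call $Y_i$ a *start* of $\ell$ if no $\ell'\in\mathcal L$ with $p(\ell')<p(\ell)$ has $Y_i,\dots,Y_{i+\lambda p(\ell')}$ as a string. The next claim is an analogue of the principle that a word which has a short local period everywhere has a short global period (compare [12]).

*Claim 3.* For each oriented $\ell\in\mathcal L$, any $p(\ell)$ consecutive terms include a start.

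By periodicity, it suffices to find one start. We use induction on $p=p(\ell)$. If no $\ell'$ with $p(\ell')<p$ shares a string of length $\lambda p(\ell')$ with $\ell$, then every term is a start. Otherwise, choose such an $\ell'$ with $p'=p(\ell')$ maximal, and orient it compatibly. Extend the common string forwards as far as possible. By Claim 2 it ends, say at $Y_e$. By induction, some $Y_i$ with
$$e-\lambda p'<i\le e-(\lambda-1)p'$$
is a start of $\ell'$.

Suppose that $Y_i$ is not a start of $\ell$. Then some $\ell''$ with $p''=p(\ell'')<p$ has $Y_i,\dots,Y_{i+\lambda p''}$ as a string. Maximality gives $p''\le p'$. Also $\ell''\ne\ell'$, because $i+\lambda p'>e$. The axes $\ell'$ and $\ell''$ share the string beginning at $Y_i$ of length $\min\{\lambda p'',(\lambda-1)p'\}$. By Claim 2, we must have $\lambda p''<(\lambda-1)p'$. So $p''<p'$ and the shared string has length $\lambda p''$. This is impossible, since $Y_i$ is a start of $\ell'$. This proves the claim.

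*Claim 4.* There is a torsion-free finite index normal subgroup $G'$ of $G$, and a $G'$-invariant function $\chi\colon\mathcal Y\to\{1,2\}$, with the following property. For each $\ell\in\mathcal L$, every string of $\ell$ of length $(3\lambda+2)p(\ell)$ has a term $Y$ with $|d_\ell(Y)-\chi(Y)L|\ge L/2$.

We construct a $G$-invariant graph $\Gamma$ with vertex set $\mathcal Y$. Take one $\ell$ from each orbit in $\mathcal L$, and put $p=p(\ell)$. Choose a start $Y_i$ of $\ell$, and a start $Y_{i'}$ of its reverse, with
$$3\lambda p\le i'-i<(3\lambda+1)p.$$
If $\operatorname{Stab}(\ell)$ contains reflections, choose $Y_{i'}$ to be the image of $Y_i$ under one of them. For each $t\in\mathbb Z$, join $Y_{i+tp}$ to $Y_{i'+tp}$ by an edge, said to *belong to* $\ell$. This set of edges is invariant under $\operatorname{Stab}(\ell)$, so we may transport it to the whole orbit of $\ell$. Each edge comes with a string joining its endpoints.

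Consider two distinct edges at a vertex $Y$, belonging to $\ell$ and $\ell'$. Read their strings from $Y$. Their common initial string has length less than $\lambda\min\{p(\ell),p(\ell')\}$. Indeed, if $\ell=\ell'$, then they leave $Y$ in opposite directions. If the axes are distinct and have equal periods, this follows from Claim 2. If the periods differ, it follows from the definition of a start.

Now take a non-trivial path in $\Gamma$ from $Y$ to $Y'$, without backtracking. List the strings of its edges. At each junction, delete both copies of the maximal common string. An edge of period $p$ loses at most $\lambda p$ terms at each end, so at least three consecutive terms survive. Replace the first and last terms of the resulting sequence by arbitrary points $x\in Y$ and $y\in Y'$.

We check that this is a chain. If $Z,Z_1,Z_2$ are consecutive terms of a string, then $d_{Z_1}(Z,Z_2)\ge L/2-O(1)$. Also, $d_V(Z,Z_1)\le L/100+O(1)$ for every $V\in\mathcal Y$ other than $Z$ and $Z_1$. This is because a shortest path from $Z$ to $Z_1$ runs alongside an admissible axis, between two consecutive major axes. At a junction, let $Z$ be the last common term. Suppose that it is followed by $Z_1,Z_2$ in one string and by $Z_1'\ne Z_1$ in the other. Then
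$$d_{Z_1}(Z_1',Z_2)\ge d_{Z_1}(Z,Z_2)-d_{Z_1}(Z,Z_1')\ge L/3,$$
and similarly at $Z_1'$. So we have a chain.

Claim 1 now has two consequences. First, $x\ne y$. Hence $Y\neq Y'$, and $\Gamma$ is a forest. Second, for each edge of the path in turn, $[x,y]$ contains a point within distance $R$ of both endpoints of that edge, regarded as subsets of $X$. Here $R$ is independent of the path, because there are finitely many orbits of edges. Consecutive such points are within $R$ of a common axis. So the union of the axes in any component of $\Gamma$ is quasi-convex. The stabiliser $E$ of the component acts coboundedly on this union, and is therefore a quasi-convex subgroup.

For $Y$ major for $\ell$, put $\chi_\ell(Y)=1$ if $d_\ell(Y)<3L/2$, and $\chi_\ell(Y)=2$ otherwise. For each edge $YY'$ belonging to $\ell$, impose the condition
$$\chi(Y)+\chi(Y')\not\equiv\chi_\ell(Y)+\chi_\ell(Y')\pmod 2.$$
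These conditions are $G$-invariant, and they have exactly two solutions on each component of the forest. The subgroup $E'\le E$ that preserves both solutions has index at most two. It is quasi-convex, and hence separable. There are finitely many orbits of components. So there is a torsion-free finite index normal subgroup $G'$ with $G'\cap E\le E'$ for every component. Choose a solution on one component from each $G'$-orbit, and translate it by $G'$. This defines $\chi$.

A string of $\ell$ of length $(3\lambda+2)p(\ell)$ contains both endpoints of an edge belonging to $\ell$. At one of them $\chi\ne\chi_\ell$, and this proves the claim.

### Joining the walls

The group $G'\cap\operatorname{Stab}(Y)$ is infinite cyclic and normal in $\operatorname{Stab}(Y)$. It therefore commutes with every element that translates along $Y$. So we may choose elements $b_Y$ with axis $Y$ such that
$$\big|\,\|b_Y\|-\chi(Y)L\,\big|\le1,\qquad b_{gY}=gb_Yg^{-1}\quad(g\in G').$$
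To do so, take a suitable power of $a_Y$ for one $Y$ in each $G'$-orbit.

Define a $G'$-invariant graph $\Delta$ with vertex set $\mathcal W\times\{\pm1\}$. Suppose that $w=(f,C)$ cuts $Y\in\mathcal Y$. Let $b$ be whichever of $b_Y^{\pm1}$ translates towards the end where $f=1$. Join $(w,\sigma)$ to $(b^\sigma w,-\sigma)$ by an edge labelled $Y$. This rule is an involution, so each vertex whose wall cuts $Y$ lies on exactly one edge labelled $Y$.

Write $(f_v,C_v)$ for the wall at a vertex $v$. For a component $\Lambda$ of $\Delta$, put $C_\Lambda=\bigcup_{v\in\Lambda}C_v$. Let $f_\Lambda$ be either of the two functions satisfying
$$f_\Lambda(x)-f_\Lambda(y)=\sum_{v\in\Lambda}\big(f_v(x)-f_v(y)\big).$$
By local finiteness, the sum is finite and $(f_\Lambda,C_\Lambda)$ is a wall. There are finitely many $G'$-orbits of vertices, so the stabiliser of $\Lambda$ in $G'$ acts coboundedly on $C_\Lambda$. A subgroup of index at most two preserves $f_\Lambda$. Hence the $G$-translates of all these walls form a wall system $\mathcal W'$.

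*Claim 5.* The system $\mathcal W'$ has the following properties.

(a) No wall cuts a member of $\mathcal Y$, and $d_Y(C)\le3L$ for every carrier $C$ and every $Y\in\mathcal Y$.

(b) Every carrier is $3L$-quasi-convex.

(c) $d_{\ell_g}(C)\le c\|g\|+5L$ for every carrier $C$ and every $g\in S$.

(d) Every axis not in $\mathcal Y$ is cut by some wall.

Let $x,y\in C_\Lambda$. Take a path $v_0,\dots,v_m$ in $\Lambda$ without backtracking, with $x\in C_{v_0}$ and $y\in C_{v_m}$. Let its labels be $Y_1,\dots,Y_m$. Consecutive labels are distinct. Both $C_{v_{i-1}}$ and $C_{v_i}$ meet $Y_i$, and they differ by $b_{Y_i}^{\pm1}$. By (1), the sequence $x,Y_1,\dots,Y_m,y$ is therefore a chain. Its points $u_i$ and $u_i'$ are near the projections of these two carriers to $Y_i$, so $d(u_i,u_i')=\chi(Y_i)L+O(1)$.

Since the carriers are $1$-quasi-convex and meet $Y_i$, the point $u_i$ is near $C_{v_{i-1}}$ and $u_i'$ is near $C_{v_i}$. By Claim 1, $[x,y]$ is thus an alternating concatenation of *wall segments*, which stay near the $C_{v_i}$, and *chords*, which stay near the $Y_i$. The chord along $Y_i$ has length $\chi(Y_i)L+O(1)$.

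Any other $Y\in\mathcal Y$ runs alongside each of these pieces for length $O(1)$, by (1). In particular, it cannot run alongside a whole chord, so it runs alongside at most three consecutive pieces. Therefore
$$d_Y(x,y)=\begin{cases}\chi(Y)L+O(1)&\text{if }Y\text{ is one of the }Y_i,\\ O(1)&\text{otherwise.}\end{cases}\tag{3}$$
This description gives (b) and the inequality in (a). Finitely many vertices of $\Lambda$ have walls that cut $Y$, and they are paired by the edges labelled $Y$. So $f_\Lambda$ has the same value on both ends of $Y$. This completes (a).

For (c), let $\ell=\ell_g$, where $g$ is conjugate to an element of $S$. Suppose that $d_\ell(x,y)>c\|g\|+5L$, and let $J$ be the interval of $\ell$ between the projections of $x$ and $y$. By (W3), a wall segment runs alongside $\ell$ for length at most $c\|g\|+O(1)$. Chords have length at most $2L+O(1)$. So a whole chord runs alongside $J$. Hence $\ell$ has a major axis, and $\|g\|\ge L/2-O(1)$ by (2).

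Call $Y\in\mathcal Y$ *interior* if $\pi_\ell(Y)$ lies in $J$, at distance at least $\|g\|$ from its ends. For such $Y$ we have $d_\ell(Y)=d_Y(x,y)+O(1)$. By (2), every $Y$ has an interior translate under a power of $g$. So (3) shows that $\ell$ is admissible, that is, $\ell\in\mathcal L$.

The element $g$ shifts the indices by at least $p(\ell)$. So a string of length $(3\lambda+2)p(\ell)$ projects into an interval of length at most $(3\lambda+3)\|g\|+O(1)$. By the choice of $c$, some such string has only interior terms. By (3), each of its terms satisfies $d_\ell(Y)=\chi(Y)L+O(1)$. This contradicts Claim 4, and proves (c).

For (d), let $\ell\notin\mathcal Y$ be an axis. We first find a vertex $v$ whose wall cuts $\ell$ and which has the following property.

$(*)$ If an edge labelled $Y_1$ joins $v$ to $v_1$, then $\pi_{Y_1}(C_{v_1})$ is at distance at least $L/2$ from $\ell$.

Suppose that $d_\ell(Y)\le L/10$ for all $Y\in\mathcal Y$. Take any $v$ whose wall cuts $\ell$. Then $\pi_{Y_1}(\ell)$ meets $\pi_{Y_1}(C_v)$ and has diameter at most $L/10+O(1)$. So it is at distance at least $9L/10-O(1)$ from $\pi_{Y_1}(C_{v_1})$, which gives $(*)$.

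Suppose instead that $d_\ell(Y)>L/10$ for some $Y$, and let $I$ be the bounded interval $\pi_Y(\ell)$. Take a wall that cuts $Y$. Translate it by a power of $a_Y$ so that its carrier projects into $I$, at distance $L/20+O(1)$ from one end of $I$. Choose the sign so that the edge labelled $Y$ moves it towards that end, and let $v$ be the resulting vertex.

The carrier $C_v$ projects well inside the overlap of $Y$ and $\ell$, so $d_\ell(C_v)<\infty$. Each end of $\ell$ can be joined to the corresponding end of $Y$ by a path whose projection to $Y$ avoids $\pi_Y(C_v)$. So this wall cuts $\ell$.

For $Y_1=Y$, property $(*)$ holds because $\pi_Y(C_{v_1})$ is at distance at least $9L/10$ from $I$. Suppose that $Y_1\ne Y$, and let $z\in\pi_{Y_1}(C_{v_1})$. Both $Y$ and $Y_1$ meet $C_v$. By (1), $\pi_Y(z)$ is near $\pi_Y(C_v)$, and so $d(z,\ell)=d(z,Y)+O(1)$. Similarly, $\pi_{Y_1}(Y)$ is near $\pi_{Y_1}(C_v)$, and so $d(z,Y)\ge L-O(1)$. This establishes $(*)$.

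Let $\Lambda$ be the component containing $v$, and let $x\in C_v\cap\ell$. If $y$ lies in the carrier of another vertex of $\Lambda$, then $[x,y]$ passes near a point $z$ of one of the sets in $(*)$. The geodesic has left $\ell$ by the time it reaches $z$. Hence $y\notin\ell$, and $\pi_\ell(y)$ is near $\pi_\ell(z)$. Since $d(z,C_v)\le3L$, it follows that $d_\ell(C_\Lambda)<\infty$. Also $f_\Lambda-f_v$ is constant on $\ell$. So $(f_\Lambda,C_\Lambda)$ cuts $\ell$. This proves the claim.

### Passing to the quotient

The constant $L$ is now fixed, and may be absorbed into $O(1)$. Put $T_Y=n\|a_Y\|$, which depends only on the orbit of $Y$. Since $T_Y\ge n\tau$, we may take $n$ so large that $T_Y$ dominates every $O(1)$ below. This choice is independent of $j$ and $S$.

By concavity of $\mu$, a passage through a cone either has length at least $2\rho$, or can be replaced by a path in $X$ that is at most $O(1)$ times longer. So $\dot X$ is uniformly quasi-isometric to the graph on the points of $X$ in which two points are adjacent if they are at distance at most $1$ or lie in a common $Y\in\mathcal Y$. Coning off uniformly quasi-convex sets in this way moves geodesics by a uniformly bounded Hausdorff distance (Proposition 2.6 of [10]). Thus:

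$$\text{geodesics of }X\text{ and of }\dot X\text{ with the same endpoints are at Hausdorff }\dot d\text{-distance }O(1).\tag{4}$$

The next two claims are versions of the Greendlinger lemma of [6] and of a lifting argument in [7].

*Claim 6.* There is a constant $\theta=O(1)$ with the following properties.

(a) If $x,y\in X$ and $d_Y(x,y)\ge\theta$, then $\dot d(x,hy)\le\dot d(x,y)$ for all $h\in K_Y$.

(b) If $x\in X$ and $1\ne k\in K$, then there are $Y\in\mathcal Y$ and $h\in K_Y$ such that $\dot d(x,hkx)\le\dot d(x,kx)-1$ and $d_Y(x,kx)\ge T_Y-\theta$.

For (a), let $0<\eta<1$. Join $x$ to $y$ by a path $\gamma$ of length at most $\dot d(x,y)+\eta$, made of finitely many paths in $X$ and passages through cones. Suppose that every passage through the cone on $Y$ has length less than $2\rho$. We show that $d_Y(x,y)=O(1)$.

Let $R=O(1)$ be large compared with $\rho$ and the constant in (4). Let $x'$ and $y'$ be the first and last points of $\gamma\cap X$ within $\dot d$-distance $R$ of $Y$. Unless $x=x'$, the $X$-geodesic $[x,x']$ stays far from $Y$, by (4). So $d_Y(x,x')=O(1)$, and similarly $d_Y(y',y)=O(1)$. If there are no such points, this argument applies to all of $[x,y]$. The part of $\gamma$ between $x'$ and $y'$ has length $O(1)$. It has $O(1)$ passages of length at least $2\rho$, and each of these moves the projection to $Y$ by $O(1)$, by (1). The rest can be replaced by paths in $X$ of total length $O(1)$. So $d_Y(x,y)=O(1)$.

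For suitable $\theta$, therefore, $\gamma$ has a passage of length at least $2\rho$ through the cone on $Y$. Reroute this passage through the apex, and apply $h$ to everything after the apex. This gives a path from $x$ to $hy$ that is no longer than $\gamma$. Letting $\eta\to0$ proves (a).

For (b), take a geodesic of $\dot X$ from $x$ to $kx$. By (iii), its length is at least $\rho/5$. Its image is a closed path in the $\delta$-hyperbolic space $\bar X$. By the local-to-global principle, this image is not a $(\rho/100)$-local $(1,2\delta)$-quasi-geodesic. So the geodesic has a subpath from $z$ to $z'$, of length $s\le\rho/100$, such that $\dot d(z,hz')<s-2\delta$ for some $h\in K$. It follows that $\dot d(x,hkx)\le\dot d(x,kx)-\delta$.

The element $h$ is non-trivial and moves $z'$ by less than $\rho/50$. By (iii), $z'$ is within $\rho/50$ of an apex. Then $h$ moves this apex by less than $2\rho$, and so fixes it. Thus $h\in K_Y$ for some $Y$. Part (a), applied to $h^{-1}$, shows that $d_Y(x,hkx)<\theta$. Since $d_Y(kx,hkx)\ge T_Y$, this proves the claim.

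*Claim 7.* Let $x,y,x',y'\in X$ satisfy $d_Y(x,y)\le2T_Y/3$ and $d_Y(x',y')\le T_Y/6$ for all $Y\in\mathcal Y$. Then for any $k_1,k_2\in K$ there is $k\in K$ with
$$\dot d(x,kx')\le\dot d(x,k_1x'),\qquad\dot d(y,ky')\le\dot d(y,k_2y').$$
Moreover, $\bar d(\bar x,\bar y)=\dot d(x,y)$, where bars denote images in $\bar X$.

Suppose that $k_1\ne k_2$. Claim 6(b) gives $Y$ and $h\in K_Y$ with $\dot d(k_1y',hk_2y')\le\dot d(k_1y',k_2y')-1$ and $d_Y(k_1y',k_2y')\ge T_Y-\theta$. By the triangle inequality,
$$d_Y(k_1x',x)+d_Y(y,k_2y')\ge T_Y/6-\theta\ge2\theta.$$
If the first term is at least $\theta$, replace $k_1$ by $h^{-1}k_1$. Otherwise, replace $k_2$ by $hk_2$. By Claim 6(a), neither $\dot d(x,k_1x')$ nor $\dot d(y,k_2y')$ increases. But $\dot d(k_1y',k_2y')$ decreases by at least $1$. So after finitely many steps $k_1=k_2$.

For the last statement, take $x'=y'=x$ and $k_1=1$. Then $kx=x$, so $\dot d(y,x)\le\dot d(y,k_2x)$ for every $k_2\in K$. This proves the claim.

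*Claim 8.* Each $\bar g\in\bar G$ of infinite order has a lift $g\in G$ such that $\ell_g\notin\mathcal Y$ and $d_Y(\ell_g)\le2T_Y/3$ for all $Y\in\mathcal Y$. The image of $\ell_g$ is at Hausdorff distance $O(1)$ from $\ell_{\bar g}$.

Choose a lift $g$ with $\|g\|$ within $1$ of the infimum over all lifts. Its axis is not in $\mathcal Y$, because $K_Y$ has finite index in $\operatorname{Stab}(Y)$. Suppose that $d_Y(\ell_g)>2T_Y/3$. Let $x\in\ell_g$ be at the beginning of the overlap with $Y$, and let $y$ lie $2T_Y/3$ further along $\ell_g$ in the direction of $g$. Then $y$ is near $Y$, and it is near $[x,gx]$ by (2). One of the generators $h$ of $K_Y$ satisfies $d(x,hy)=T_Y/3+O(1)$. Hence
$$\|hg\|\le d(x,hy)+d(y,gx)\le\|g\|-T_Y/3+O(1),$$
contrary to the choice of $g$.

By Claim 7 and (4), the image of each segment of $\ell_g$ is at Hausdorff distance $O(1)$ from a geodesic of $\bar X$ with the same endpoints. The image of $\ell_g$ is also $\bar g$-invariant, so the claim follows.

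Now let $\bar S$ be any finite set of elements of infinite order in $\bar G$. We specify $S$ to consist of lifts of these elements, chosen as in Claim 8. It remains to push $\mathcal W'$ down to $\bar X$.

Let $(f,C)\in\mathcal W'$. By Claims 5(a) and 6(b), the translates $kC$ for $k\in K$ are pairwise disjoint. They therefore form a locally finite family. Let $\Phi\colon X\to\mathbb Z/2$ be either of the two functions satisfying
$$\Phi(x)-\Phi(y)=\sum_{k\in K}\big(f(kx)-f(ky)\big).$$
It is locally constant outside $KC$.

For $h\in K$, the difference $\Phi(hx)-\Phi(x)$ is independent of $x$, and so defines a homomorphism $K\to\mathbb Z/2$. Take $h=a_Y^n$ and $x\in Y$. The part of the sum indexed by a coset $k\langle h\rangle$ telescopes to the difference between the values of $f$ on the two ends of $kY$. This is zero by Claim 5(a). The elements $a_Y^n$ generate $K$, so $\Phi$ descends to a function $\bar f$ on $X/K$.

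If the base of a cone misses $KC$, then $\Phi$ is constant on this base, and we extend $\bar f$ over the image of the cone by that constant. Extend $\bar f$ by zero over the interiors of the remaining cones. Let $\bar C$ be the closure of the union of the images of $C$ and of these remaining cones. Then $(\bar f,\bar C)$ is a wall in $\bar X$, and $\bar C$ is near the image of $C$. A subgroup of index at most two in the stabiliser of $(f,C)$ preserves this wall. So all the walls obtained in this way form a wall system $\bar{\mathcal W}$ for $\bar G$.

*Claim 9.* The system $\bar{\mathcal W}$ is $(O(1),\bar S)$-good.

By Claims 5(a) and 7, a geodesic of $\dot X$ between points of $C$ maps to a geodesic of $\bar X$. Together with (4) and Claim 5(b), this gives (W2).

Let $\bar g$ have infinite order, let $g$ be a lift as in Claim 8, and put $\ell=\ell_g$. We show that
$$d_{\ell_{\bar g}}(\bar C)\le\sup_{k\in K}\operatorname{diam}_{\dot d}\,\pi_\ell(kC)+O(1).\tag{5}$$
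Take $x',y'\in C$. Choose $x,y\in\ell$ whose images are near the projections of $\bar x'$ and $\bar y'$ to $\ell_{\bar g}$. Unless $\bar d(\bar x,\bar y)=O(1)$, we have
$$\bar d(\bar x',\bar y')\ge\bar d(\bar x',\bar x)+\bar d(\bar x,\bar y)+\bar d(\bar y,\bar y')-O(1).$$
Claim 7 then gives $k\in K$ with
$$\dot d(kx',ky')\ge\dot d(kx',x)+\bar d(\bar x,\bar y)+\dot d(y,ky')-O(1).$$
Let $x_0\in\pi_\ell(kx')$ and $y_0\in\pi_\ell(ky')$. The $X$-geodesic $[kx',x]$ passes near $x_0$, so $\dot d(kx',x_0)\le\dot d(kx',x)+O(1)$ by (4). The same holds for $y_0$. Hence $\dot d(x_0,y_0)\ge\bar d(\bar x,\bar y)-O(1)$, which proves (5).

Suppose that $\bar g\in\bar S$ and that $g\in S$ is its chosen lift. By Claim 5(c), $\pi_\ell(kC)$ is near a segment $[z,g^cz]$ with $z\in\ell$. By (4) and Claims 7 and 8, its $\dot d$-diameter is at most
$$\dot d(z,g^cz)+O(1)=\bar d(\bar z,\bar g^c\bar z)+O(1)\le c\|\bar g\|+O(1).$$
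So (5) gives (W3), with the same constant $c$.

Finally, let $\bar g$ be any element of infinite order. By Claim 5(d), some $(f,C)\in\mathcal W'$ cuts $\ell$. Let $1\ne k\in K$, and suppose that a geodesic between points of $kC$ passes near $\ell$. By Claim 5(b), some $y\in C$ has $ky$ near $\ell$. Since $C$ meets $\ell$, Claims 5(a) and 8 give $d_Y(y,ky)\le2T_Y/3+O(1)$ for every $Y\in\mathcal Y$. This contradicts Claim 6(b).

Hence, for all $k\ne1$, the set $kC$ misses $\ell$ and $d_\ell(kC)=O(1)$. So $\Phi-f$ is constant on $\ell$, and $d_{\ell_{\bar g}}(\bar C)$ is finite by (5). Since the image of $\ell$ is near $\ell_{\bar g}$, the wall $(\bar f,\bar C)$ cuts $\ell_{\bar g}$. This gives (W1), and proves the claim.

The bound in Claim 9 depends only on $\delta$, $\rho$ and $D$, because the inductive hypothesis was used only after rescaling, with constant $1$. Choose $\alpha$ to be at least this bound, and large enough for $X_0$. Then choose $\varepsilon\le1/\alpha$, and finally take $n$ large. This completes the induction, and proves Proposition 2.2 and Theorem 1.3. $\square$

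## 3. Applications to Dehn surgery

Theorem 3.1 of [11] concerns a link in a 3-manifold with large fundamental group. It provides an integer, depending on the link, such that surgery preserves largeness whenever this integer divides the distance from each surgery slope to the corresponding meridian. Theorem 1.1 removes the dependence on the link. As usual, the distance $\Delta(s,s')$ between two slopes on a torus is their minimal intersection number.

**Theorem 3.1.** *Let $M$ be a compact orientable 3-manifold, and suppose that $\pi_1(M)$ has a normal subgroup of finite index $m$ that maps onto a non-abelian free group. Let $n\ge N$. Take any link in $M$, with meridians $\mu_1,\dots,\mu_r$, and any surgery slopes $s_1,\dots,s_r$ such that $mn$ divides each $\Delta(\mu_i,s_i)$. Then the resulting manifold $M'$ has large fundamental group.*

*Proof.* We follow the deduction in [11]. Choose a longitude $\lambda_i$ for each component, and write $s_i=\mu_i^{p_i}\lambda_i^{q_i}$, so that $|q_i|=\Delta(\mu_i,s_i)$. Killing the meridians in $\pi_1(M')$ gives $\pi_1(M)/\langle\!\langle\lambda_1^{q_1},\dots,\lambda_r^{q_r}\rangle\!\rangle$. This group maps onto $\pi_1(M)/\langle\!\langle\lambda_1^{mn},\dots,\lambda_r^{mn}\rangle\!\rangle$, which is large by Theorem 1.1. $\square$
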